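\documentclass[12pt]{article}
\title{Model completeness and stability in globally valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\newcommand{\Div}{\operatorname{Div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

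\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}

\begin{document}
\maketitle

\begin{abstract}
  We show that the theory of globally valued fields has a model
  companion, as conjectured by Ben Yaacov and Hrushovski, and that its
  completions are stable and decidable.  In particular, the field of
  algebraic numbers with the Weil height has a model complete, stable,
  decidable theory in continuous logic.  The same is true of the
  algebraic closures of $\Qq(t)$ and $\Ff_p(t)$.
\end{abstract}

\section{Introduction}
Let $k$ be one of the fields $\Qq^{alg}$, $\Qq(t)^{alg}$,
$\Ff_p(t)^{alg}$.  Regard $k$ as a structure in continuous logic, with
the discrete metric, the field operations, and a real-valued predicate
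for the logarithmic Weil height on each projective space.  This makes
$k$ a \emph{globally valued field} (GVF) in the sense of Ben Yaacov and
Hrushovski.  Roughly, a GVF is a field with a measure on its space of
absolute values, subject to the product formula.

We prove three things.
\begin{enumerate}
\item The theory of $k$ is model complete.  It is the model companion
  of the theory of GVFs which agree with $k$ on the characteristic and
  on the height of $2$ (Theorem~\ref{companion}).
\item The theory of $k$ is decidable: the value of any sentence can be
  computed to any given precision (Corollary~\ref{decidable}).
\item The theory of $k$ is stable (Theorem~\ref{stable}).
\end{enumerate}
Up to rescaling the height, every GVF falls under (1) for some $k$.

Johnson \cite{J} studied algebraically closed fields with finitely
many valuation rings.  He showed that they become model complete once
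the joins of the rings are named, that their common theory is
decidable, and that they have finite burden.  He also showed that two
incomparable valuations already produce the independence property.
Montenegro and Rideau-Kikuchi \cite{MR} bound the burden for a wider
class of fields with finitely many orderings and valuations.  The
fields of arithmetic have infinitely many valuations, tied together by
the product formula, and (1)--(3) are the counterparts of Johnson's
theorems in that setting.  The classification-theoretic outcome is
different: when the valuations are seen only through their averages,
there is no order property at all.

Statement (1) settles the model companion conjecture of Ben Yaacov and
Hrushovski; see \cite{BDHS}.  The closest earlier results known to us
are that $k$ itself is existentially closed, proved for function
fields by Ben Yaacov and Hrushovski \cite{BH} and for $\Qq^{alg}$ by
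Szachniewicz \cite{Sz}.  We use both theorems.  They concern systems
with parameters in $k$, whereas model completeness requires a
criterion for solvability which is uniform in the parameters.  A
related uniformity, the continuity of heights of varieties in
families, is proved in \cite{DHS}.  Ben Yaacov and Hrushovski have
also announced stability for quantifier-free formulas.  We reprove
this on the way to (3).

Here is an informal account of the proofs.  Let $F/K$ be a finitely
generated extension of a GVF.  A GVF structure on $F$ is a linear
functional $\alpha$ on a space of divisors.  We show that $\alpha$,
after a small perturbation, can be read off from any divisors which
nearly maximize the arithmetic volume subject to $\alpha = 1$.  This
has two consequences.  First, there are few quantifier-free types.
Second, the existence of a structure close to $\alpha$ is certified by
finitely many estimates on volumes, and these estimates are
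first-order.  This gives the model companion.

To pass from quantifier-free types to complete types, we need a supply
of amalgamation bases.  In \cite{J}, the algebraically closed fields
serve this purpose.  Here we use \emph{balanced} subfields, defined by
an inequality between the height of a vector and the height of the
smallest rational subspace containing it.  We prove that one can
amalgamate over them, and that over a model every tuple lies in a
countably generated balanced subfield.

The duality between divisors and curve classes behind the first step
comes from \cite{BDPP, BFJ, LX}, and its arithmetic form is central to
\cite{Sz}.  Our volumes are the filtered Okounkov volumes of Boucksom
and Chen \cite{BC}.  In place of differentiability of the volume we
use an elementary inequality, Lemma~\ref{key}.  The same inequality
yields the balanced subfields.  There we tensor together many
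independent unstable objects, as in \cite{FW}, and find sections by a
weighted count modelled on the Golod--Shafarevich inequality \cite{GS}.

In \S\ref{sec:gvf} we recall GVFs and isolate three properties of $k$.
The basic inequality is in \S\ref{sec:bundles}, and its consequences
for volumes are in \S\ref{sec:vol}.  We axiomatize the model companion
in \S\ref{sec:T}.  Amalgamation is treated in \S\ref{sec:amalg} and
stability in \S\ref{sec:stable}.  Some questions are collected in
\S\ref{sec:open}.

\subsection{Notation}
The letter $k$ always denotes one of the three kinds of field above.
We write $r^+ = \max(r,0)$.  If $a = (a_1,\ldots,a_m)$ is a tuple, then
$a^n = (a_1^n,\ldots,a_m^n)$.  For a multi-index $\mu$, the monomial
$a^\mu$ and the length $|\mu|$ have their usual meanings.

We use unbounded continuous logic \cite{BY}, as in \cite{BDHS}.
Formulas are built from polynomial equations and heights of tuples of
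polynomials, using continuous connectives and the quantifiers $\inf$
and $\sup$.  A quantified variable is restricted to bounded height by
a continuous cutoff, and ultraproducts consist of sequences of bounded
height.  A GVF $K$ is \emph{existentially closed} (e.c.) if every
finite system of equations, inequations, and strict inequalities
between heights, with parameters in $K$, is solvable in $K$ as soon as
it is solvable in an extension.

\section{Globally valued fields} \label{sec:gvf}
Let $F$ be a finitely generated field.  A \emph{place} $v$ of $F$ is
either a non-archimedean absolute value, possibly trivial, or a
function $|x|_v = |\sigma(x)|^\lambda$ with $\sigma : F
\hookrightarrow \Cc$ and $\lambda > 0$.  Put $I(v) = 0$ in the first
case and $I(v) = \lambda$ in the second.  For a non-zero tuple $a$
from $F$, let $[a]$ be the function
\begin{equation*}
  v \mapsto \log \max_i |a_i|_v.
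\end{equation*}
The functions $q([a] - [f])$ with $q \in \Qq_{>0}$ form a vector
lattice $\Div_0(F)$ over $\Qq$.  Let $\Div(F)$ consist of the functions
$M$ such that for every $\varepsilon > 0$ there is $M' \in \Div_0(F)$
with $|M - M'| \le \varepsilon I$.  We call these functions
\emph{divisors}.  For example, $I = [1,2]/\log 2$ is a divisor.

Places extend to finitely generated extensions, so we can define
$\Div_0(F)$ and $\Div(F)$ for any field $F$ as direct limits.  An
inequality between divisors is always meant to hold at every place of
some finitely generated subfield over which it makes sense.

\begin{definition}
  A \emph{GVF structure} on $F$ is a $\Qq$-linear map $\deg :
  \Div_0(F) \to \Rr$ such that $\deg M \ge 0$ for $M \ge 0$, and $\deg
  [x] = 0$ for $x \in F^\times$.  We write $h(a) = \deg [a]$ and
  $\hgt(x) = h(1,x)$.
\end{definition}
This is one of the equivalent definitions in \cite{BDHS}.  The map
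$\deg$ extends to $\Div(F)$ by continuity.  After rescaling, we always
assume $\deg I \in \{0,1\}$.  A GVF structure extends to every field
extension \cite{BDHS}.

\begin{fact}[\cite{BH, Sz}] \label{ec}
  The GVF $k$ is existentially closed.
\end{fact}
A GVF with the same characteristic and the same $\hgt(2)$ as $k$ has
an extension containing $k$.  By Fact~\ref{ec}, it therefore embeds in
an ultrapower of $k$.

Inequalities between divisors have algebraic certificates.  This is a
form of the positivity criterion in \cite{BDHS}; we include a proof.
\begin{lemma} \label{integral}
  Let $x \in F^\times$, let $y$ be a tuple from $F^\times$, and let
  $\rho > 1$.  If $[x] \le [y]$, there is an identity
  \begin{equation} \label{identity}
    1 = \sum_{\mu \ne 0} c_\mu (y/x)^\mu, \qquad c_\mu \in \Zz, \qquad
    \sum_\mu |c_\mu| \rho^{-|\mu|} < 1.
  \end{equation}
  Conversely, (\ref{identity}) implies $[x] \le [y] + (\log \rho) I$.
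  It also implies that for some $n_0$ and all $n \ge n_0$ we have $x^n
  = \sum_{j < n_0} x^j P_j(y)$, where $P_j$ is an integral form of
  degree $n - j$ and the absolute values of all the coefficients sum
  to at most $\rho^n$.
\end{lemma}
\begin{proof}
  Give $R = \Zz[y/x]$ the seminorm $\|r\| = \inf \sum |c_\mu|
  \rho^{-|\mu|}$, taken over all ways of writing $r = \sum c_\mu
  (y/x)^\mu$.  If $\|1\| < 1$ we get (\ref{identity}).  Otherwise the
  completion of $R$ is a non-zero Banach ring, so it has a bounded
  multiplicative seminorm (\cite{Ber} Theorem 1.2.1).  This satisfies
  $|y_i/x| < 1$ for all $i$.

  If the seminorm is non-archimedean, the $y_i/x$ generate a proper
  ideal of $R$, and some discrete valuation of $\Frac(R)$ is positive
  on it.  If it is archimedean, it comes from a complex point of
  $\Spec R$, which we can perturb to an embedding $R \hookrightarrow
  \Cc$.  In both cases we get a place violating $[x] \le [y]$.

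  The converse follows from the triangle inequality.  For the last
  statement, let $n_0$ be the largest $|\mu|$ in (\ref{identity}), and
  repeatedly replace $x^j$ by $\sum c_\mu y^\mu x^{j - |\mu|}$ when $j
  \ge n_0$.  If a monomial $x^j y^\mu$ has weight $\rho^j$, this does
  not increase the weighted sum of the coefficients.
\end{proof}

Give $F^m$ the maximum norm at non-archimedean places and the norm
$(\sum |\sigma z_i|^2)^{\lambda/2}$ at archimedean ones.  Then $\log
\|z\|$ is a divisor for $z \ne 0$.  Indeed, it is the limit of
$[a_n]/2n$, where $a_n$ lists the terms $\binom{n}{\mu} z^{2\mu}$ with
$|\mu| = n$.  Put $h_2(z) = \deg \log \|z\|$.  For a subspace $V
\subseteq F^m$, let $h(V)$ be $h_2$ of its Pl\"ucker vector.  For an
irreducible $Y \subseteq \Pp^m$, let $h(Y)$ be the height of the tuple
of coefficients of its Chow form.

\begin{fact}[Absolute Siegel lemma] \label{siegel}
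  Every subspace $V \subseteq k^m$ of dimension $r \ge 1$ has a basis
  $e_1,\ldots,e_r$ with $\sum h_2(e_i) \le h(V) + r \log r + 1$.
\end{fact}
For $\Qq^{alg}$ this follows from Zhang's theorem on successive minima
\cite{Z}; see \cite{DP} Lemme 4.7.  For function fields see \cite{RT}.

Fix a computable function $C(m)$, large enough for Lemma~\ref{k-rich}
and Fact~\ref{HS} below.
\begin{definition}
  A GVF $K$ is \emph{rich} if it is algebraically closed, has an
  element of height between $1$ and $2$, and satisfies the following.
  \begin{enumerate}
  \item[(S)] Fact~\ref{siegel} holds in $K$.
  \item[(D)] If $B \in \Div_0(K)$, $\deg B > 0$, and $\varepsilon >
    0$, there are $c, c' \in K^\times$ such that $\deg \bigl|[c,c'] -
    B\bigr| \le \varepsilon$.
  \item[(L)] If $Y \subseteq \Pp^m$ is irreducible of dimension $d \ge
    1$ and degree $\delta$, there are linear forms
    $\ell_1,\ldots,\ell_d$, whose coefficients $\lambda$ satisfy
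    $h(1,\lambda) \le 1$, which cut $Y$ transversally in a set $P$ of
    $\delta$ smooth points with
    \begin{equation*}
      \sum_{p \in P} h(p) \ge h(Y) - C(m) \delta.
    \end{equation*}
  \end{enumerate}
\end{definition}

\begin{lemma} \label{k-rich}
  The GVF $k$ is rich.
\end{lemma}
\begin{proof}
  Let $B \in \Div_0(k)$ have degree $\ge 0$, and let $\lambda$ be a
  tuple of indeterminates.  Above each of the usual places $w$ of $k$,
  take the Gauss norm of radius $e^{B(w)}$ on $k(\lambda)$, or the
  Haar measure on the torus of that radius if $w$ is archimedean.  For
  an irreducible polynomial $Q$, the integral of $\log |Q|$ over all
  these places is non-negative, as one sees from the lexicographically
  leading term.  Give this mass to the place $e^{-\ord_Q}$.  The
  result is a GVF structure on $k(\lambda)$ extending that of $k$.

  In this structure $\deg \bigl|[\lambda_1,\lambda_2] - B\bigr| = 0$,
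  so (D) follows from Fact~\ref{ec}.

  For (L), take $B = 0$, and let $\lambda$ be the coefficients of $d$
  linear forms.  Then $h(1,\lambda) = 0$.  Write the Chow form of $Y$
  as $G(\lambda,u) = \sum G_\mu(\lambda) u^\mu$.  It is irreducible,
  so the $G_\mu$ have no common factor.  The coefficients of a complex
  polynomial are bounded by its Mahler measure times $2$ to the sum of
  its partial degrees.  Therefore
  \begin{equation*}
    h\bigl((G_\mu(\lambda))_\mu\bigr) \ge h(Y) - d(m+1)\delta \log 2.
  \end{equation*}
  By Fact~\ref{ec}, we can specialize $\lambda$ into $k$, keeping
  transversality and changing both heights by less than $1$.  Then
  $G(\lambda,u)$ is proportional to $\prod_{p \in P} \langle u, p
  \rangle$, so its height is at most $\sum h(p) + \delta \log(m+1)$.
\end{proof}

\section{Bundles and linear systems} \label{sec:bundles}
Subspaces and quotients of $F^m$ inherit a norm at each place.  Norms
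are computed after extending scalars to the completion, or to $\Cc$ at
an archimedean place.  If $E$ is such a subquotient and $M \in
\Div(F)$, let $E(M)$ denote $E$ with its norms multiplied by $e^{-M}$.
A \emph{bundle} over $F$ is a space with norms isometric to some
$E(M)$.  We write $\Oo(M)$ for $F(M)$.

Bundles are closed under subspaces, quotients, duals, tensor products,
exterior powers, and $E \mapsto E^{\oplus n}$.  Every bundle is
isometric to $V(M)$ for a \emph{subspace} $V$ of some $F^n$.  Indeed,
wedging with $\det V_0$ embeds $(V_1/V_0) \otimes \det V_0$
isometrically in an exterior power of $F^m$.  In particular, a bundle
of rank one is some $\Oo(M)$, with $M$ unique up to a term $[x]$.

If $F$ is a GVF and $\det E \cong \Oo(M)$, put $\deg E = \deg M$.  Thus
$\deg V = -h(V)$.  We will use the following facts of linear algebra.
\begin{itemize}
\item $\deg E = \deg E' + \deg E/E'$ for $E' \subseteq E$.
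\item (Hadamard) If $E$ is the direct sum of lines $L_i$, not
  necessarily orthogonal, then $\deg E \ge \sum \deg L_i$.
\item If there is a linear bijection $E \to E'$ of operator norm at
  most $e^B$, then $\deg E' \ge \deg E - \rk E \cdot \deg B$.
\end{itemize}

Now let $K$ be a GVF and let $F$ be any field extension.  No GVF
structure on $F$ is needed for the next definition.
\begin{definition}
  Let $G$ be a bundle over $F$.  A \emph{system} in $G$ is a bundle
  $U$ over $K$ with an injective $K$-linear map $U \to G$, such that
  $U \otimes_K F \to G$ has operator norm at most $1$ at every place.
  Let $\varphi(G) \in [0,\infty]$ be the supremum of $\deg U$ over all
  systems in $G$.  We write $\varphi(M)$ for $\varphi(\Oo(M))$.
\end{definition}
One should think of $\varphi(G)$ as the number of independent global
sections of $G$.

\begin{lemma} \label{key}
  Let $W \subseteq F^n$ be a subspace of dimension $r$, and let
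  $\Oo(M_1), \ldots, \Oo(M_{n-r})$ be the successive quotients of a
  full flag in $F^n/W$.  Then for every bundle $G$ over $F$,
  \begin{equation*}
    n \varphi(G) \le \varphi(G \otimes W) + \sum_{j = 1}^{n-r}
    \varphi(G(M_j)).
  \end{equation*}
\end{lemma}
\begin{proof}
  If $U$ is a system in $G$, then $U^{\oplus n}$ is a system in $G
  \otimes F^n$.  So $n \varphi(G) \le \varphi(G \otimes F^n)$.  If $U$
  is a system in $H$ and $H' \subseteq H$, then $U \cap H'$ is a
  system in $H'$ and $U/(U \cap H')$ is a system in $H/H'$.  So
  $\varphi(H) \le \varphi(H') + \varphi(H/H')$.  Apply this along the
  flag.
\end{proof}

Suppose that $K$ is algebraically closed and $F/K$ is finitely
generated, of transcendence degree $d \ge 1$.  Fix a normal projective
model of $F$, and set
\begin{equation*}
  \gamma(M) = \sum_Z (\text{degree of } Z) \cdot M(e^{-\ord_Z}),
\end{equation*}
where $Z$ ranges over its prime divisors.  This is a GVF structure on
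$F$ which vanishes on $\Div(K)$.  Let $H^0(M)$ be the $K$-space of $s
\in F$ with $|s| \le e^M$ at all these places.  It contains every
system in $\Oo(M)$.  The multiplicity of an effective divisor at a
smooth point is at most its degree.  Counting Taylor coefficients, we
get
\begin{equation} \label{h0}
  \dim H^0(M) \le (1 + \gamma(M))^d \text{ if } \gamma(M) \ge 0,
  \qquad H^0(M) = 0 \text{ if } \gamma(M) < 0.
\end{equation}

\section{Volumes} \label{sec:vol}
Throughout this section, $K$ is a rich GVF and $F = K(X)$, where $X$
is an irreducible affine variety of dimension $d \ge 1$ with
coordinates $x = (x_1,x_2,\ldots)$.  We assume that $X$ is in
\emph{standard position}: the origin is a smooth point, and
$x_1,\ldots,x_d$ are local parameters there.  This can be arranged by
an affine change of coordinates.  Let $\nu : F^\times \to \Zz^d$ be
the valuation given by the lexicographically least exponent in the
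Taylor expansion.  On the non-zero elements of an $r$-dimensional
$K$-subspace of $F$, it takes exactly $r$ values.

Fix $\pi \in K$ with $\hgt(\pi) > 2$, and put $\Theta = [1,x] +
[1,\pi]$.  For $M, M' \in \Div_0(F)$, write $M \preceq M'$ if
\begin{equation*}
  n(M' - M) \ge [s] + B
\end{equation*}
for some $n \ge 1$, $s \in F^\times$, and $B \in \Div_0(K)$ with $\deg
B \ge 0$.  Say that $M$ is \emph{big} if $\varepsilon \Theta \preceq
M$ for some rational $\varepsilon > 0$.

\begin{remark} \label{unit}
  For every $M \in \Div_0(F)$ there are $j \ge 1$, $s \in F^\times$,
  and $B \in \Div_0(K)$ with $M + j\Theta \ge [s] + B$ and $\deg B >
  1$.  Indeed, $M \ge [s] - [P_1(x),\ldots,P_l(x)]$ for some $s$ and
  some polynomials $P_i$ over $K$, and $[P_1(x),\ldots,P_l(x)] \le
  j[1,x] + B'$ for some $B' \in \Div_0(K)$ and all large $j$.
  Consequently, the big divisors form a convex cone which meets every
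  line in an open set.
\end{remark}

For an integer $t \ge 1$, let $H^0(M)^t$ be the $K$-span of those $s
\in F^\times$ such that $[s] + B \le M$ for some $B \in \Div_0(K)$
with $\deg B > t$.  Define
\begin{align*}
  \Gamma(M) &= \{(\nu(s),t) : t \ge 1,\ 0 \ne s \in H^0(M)^t\}
  \subseteq \Zz^{d+1}, \\
  \vol(M) &= (d+1)! \, \sup_{n \ge 1} \frac{\Leb(\conv
    \Gamma(nM))}{n^{d+1}}.
\end{align*}

\begin{lemma} \label{vol-basic}
  Let $M \in \Div_0(F)$.
  \begin{enumerate}
  \item The function $\vol$ is finite, homogeneous of degree $d+1$,
    and monotone for $\preceq$.  If $\vol(M) > 0$, then $M \succeq 0$.
    On big divisors, $\vol^{1/(d+1)}$ is positive and concave.
  \item $\limsup_n (d+1)! \, \varphi(nM)/n^{d+1} \le \vol(M)$.  If $M$
    is big, the limit exists and equals $\vol(M)$.
  \item If $M$ is big and $\alpha_0$ is a GVF structure on $F$
    extending that of $K$, then $\vol(M) \le (d+1)! \, \alpha_0(M)
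    \gamma(M)^d$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We have $\Gamma(M) + \Gamma(M') \subseteq \Gamma(M + M')$.  The sets
  $\Gamma(nM)/n$ are uniformly bounded: the last coordinate is at most
  $\alpha_0(M)$, and the others are bounded as for any Okounkov body
  (\cite{LM} \S 1).  Now (1) follows from the definitions and the
  Brunn--Minkowski inequality, since $\Gamma(\Theta)$ contains the
  points $(0,1)$, $(0,2)$, and $(\nu(x_i),1)$ for $i \le d$.

  By counting lattice points, $\limsup (d+1)! \, |\Gamma(nM)|/n^{d+1}
  \le \vol(M)$.  If $M$ is big, the semigroup $\bigcup_n \Gamma(nM)
  \times \{n\}$ generates $\Zz^{d+2}$, by the points just listed and
  Remark~\ref{unit}.  In this case the limit exists and equals
  $\vol(M)$, by the theorem on growth of semigroups (\cite{LM}
  Proposition 2.1, \cite{KK}).  Together with (\ref{h0}), this gives
  (3).

  For (2), it remains to see that $\varphi(M) = |\Gamma(M)| + O(r \log
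  (r+1))$, where $r = \dim H^0(M)$.  Note that $|\Gamma(M)| = \sum_{t
    \ge 1} \dim H^0(M)^t$.  By (S), a system $U$ is a direct sum of
  lines whose degrees add up to at least $\deg U - O(r \log(r+1))$.  A
  line of degree $> t$ lies in $H^0(M)^t$.  This bounds $\varphi(M)$
  from above.

  For the other direction, choose a basis $s_j$ of $H^0(M)^1$ adapted
  to the filtration, with $[s_j] + B_j \le M$, $\deg B_j > t_j \ge 1$,
  and $\sum t_j = |\Gamma(M)|$.  Approximate $B_j$ by $[c_j,c_j']$
  using (D), and let $a$ be the tuple of all $s_jc_j$ and $s_jc'_j$.
  We obtain
  \begin{equation} \label{generators}
    h(c_j,c_j') > t_j, \qquad [a] \le M + B,
  \end{equation}
  where $B \in \Div_0(K)$ has arbitrarily small degree.  Give the span
  of the $s_j$ the quotient norm defined by the generators $a$.  Its
  degree is $\sum h_2(c_j,c_j') \ge |\Gamma(M)|$.  After twisting by
  $-B - \log(2r) I$, it is a system in $\Oo(M)$.
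\end{proof}

Let $f = (f_1,\ldots,f_m)$ be a tuple from $F^\times$ with $f_1 = 1$.
The \emph{steps} of $f$ are the divisors
\begin{equation*}
  D_1 = -[f], \qquad D_j = [f_1,\ldots,f_j] - [f_1,\ldots,f_{j-1}]
  \quad (2 \le j \le m).
\end{equation*}
Their sum is zero.

\begin{lemma} \label{convex}
  If $M$ is big and $t > 0$ is rational, then $m \vol(M) \le \sum_{j =
    1}^m \vol(M + tD_j)$.
\end{lemma}
\begin{proof}
  Take $n$ with $tn \in \Zz$.  Apply Lemma~\ref{key} to $G = \Oo(nM)$
  and the line $W$ spanned by $f^{tn}$, using the flag $W + \langle
  e_{j+1},\ldots,e_m \rangle$.  If $N_j = \log
  \|(f_1^{tn},\ldots,f_j^{tn})\|$, then $W \cong \Oo(-N_m)$, and the
  successive quotients are $\Oo(N_j - N_{j-1})$.  These divisors
  differ from the $tnD_j$ by at most $(\log m) I$.  By (\ref{h0}), this
  affects $\varphi$ by $O(n^d)$.  Now use Lemma~\ref{vol-basic}.2.
\end{proof}

Let $\alpha = \alpha_0 + \varepsilon \gamma$, where $\alpha_0$ is a
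GVF structure on $F$ extending that of $K$, and $\varepsilon > 0$.
Then $\alpha$ is another such structure; we call it \emph{interior}.
By Lemma~\ref{vol-basic}.3,
\begin{equation*}
  \kappa = \sup_{M \text{ big}} \frac{\vol(M)}{\alpha(M)^{d+1}}
\end{equation*}
is finite and positive.  By adding small multiples of $\Theta$, we see
that
\begin{equation} \label{polar}
  \vol(M) \le \kappa \, (\alpha(M)^+)^{d+1} \quad \text{for all } M \in
  \Div_0(F).
\end{equation}
A sequence of big divisors $M_n$ is \emph{$\alpha$-extremal} if
$\alpha(M_n) \to 1$ and $\vol(M_n) \to \kappa$.  Such a sequence
remembers $\alpha$:

\begin{lemma} \label{tangent}
  Let $(M_n)$ be $\alpha$-extremal, and let $D$ be a step of some
  tuple.  As $t \to 0^+$, both the lower and the upper limit of
  $\vol(M_n + tD)$ in $n$ are equal to
  \begin{equation*}
    \kappa \bigl(1 + (d+1) t \alpha(D)\bigr) + O(t^2).
  \end{equation*}
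\end{lemma}
\begin{proof}
  The upper bound is (\ref{polar}).  For the lower bound, use
  Lemma~\ref{convex} together with the upper bounds for all the other
  steps of the tuple, recalling that $\sum \alpha(D_j) = 0$.
\end{proof}

\begin{corollary} \label{few}
  A countably generated field extension of $K$ has at most
  $|K|^{\aleph_0}$ GVF structures extending that of $K$.
\end{corollary}
\begin{proof}
  It is enough to treat $F$.  By Lemma~\ref{tangent}, $\alpha_0$ is
  determined by any $(\alpha_0 + \gamma)$-extremal sequence, and
  $|\Div_0(F)| \le |K|$.
\end{proof}

In the other direction, every big divisor gives rise to a functional.
\begin{lemma} \label{support}
  If $M$ is big, there is a GVF structure $\beta$ on $F$ such that
  $\beta(M) = 1$ and
  \begin{equation*}
    \vol(M') \le \vol(M) \, (\beta(M')^+)^{d+1} \quad \text{for all } M'
    \in \Div_0(F).
  \end{equation*}
  Its restriction to $\Div_0(K)$ is a non-negative multiple of $\deg$.
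\end{lemma}
\begin{proof}
  The function $g = (\vol/\vol(M))^{1/(d+1)}$ is concave and
  homogeneous on the big cone.  By Remark~\ref{unit} and Hahn--Banach,
  there is a $\Qq$-linear $\beta$ with $\beta(M) = 1$ and $\beta \ge
  g$ on that cone.  If $M' \succeq 0$, then $M' + \varepsilon \Theta$
  is big for every $\varepsilon > 0$, so $\beta(M') \ge g(M') \ge 0$.
  All the assertions follow.
\end{proof}

Lower bounds on a volume come from finitely many sections.  We also
need upper bounds which depend on finitely many data.  Say that a
tuple $a = (a_0,\ldots,a_m)$ is \emph{padded} if it consists of all
products of an entry of some non-zero tuple $a'$, an entry of $(1,x)$,
and an entry of $(1,\pi)$.  Then $[a] = [a'] + \Theta$ is big, and $a$
maps $X$ birationally to a variety $Y_a \subseteq \Pp^m$.  Let
$\delta_a$ be the degree of $Y_a$, and put
\begin{equation*}
  \chi(a) = h(Y_a) + C(m) \delta_a.
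\end{equation*}

\begin{fact}[Arithmetic Hilbert--Samuel formula] \label{HS}
  Let $Y \subseteq \Pp^m_k$ be irreducible, of dimension $d$ and
  degree $\delta$, with normalization $\tilde{Y}$.  Give
  $H^0(\tilde{Y},\Oo(n))$ the supremum norms for the standard metrics
  on $\Oo(1)$.  Its arithmetic degree is $h_{FS}(Y) n^{d+1}/(d+1)! +
  o(n^{d+1})$, where the Fubini--Study height $h_{FS}(Y)$ satisfies
  $|h_{FS}(Y) - h(Y)| \le C(m) \delta$.
\end{fact}
See \cite{Z} Theorem 1.7 for the formula, and \cite{BGS} \S 4.3 for the
comparison of heights, with explicit constants.  For function fields
this is asymptotic Riemann--Roch.

\begin{corollary} \label{upper}
  If $K = k$ and $a$ is padded, then $\vol([a]) \le \chi(a)$.
\end{corollary}
\begin{proof}
  A system $U$ in $\Oo(n[a])$ maps into $H^0(\tilde{Y}_a,\Oo(n))$
  without increasing norms.  The latter space is spanned by products
  of monomials with finitely many fixed sections.  So its degree is at
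  least $\deg U - O(n^d \log n)$.  Now use Lemma~\ref{vol-basic}.2.
\end{proof}

Over an arbitrary rich field, we can prove the opposite inequality.
\begin{lemma} \label{lower}
  If $a$ is padded, then $\vol([a]) \ge \chi(a) - C'(m) \delta_a$,
  where $C'(m)$ depends only on $m$.
\end{lemma}
\begin{proof}
  Let $R$ be the homogeneous coordinate ring of $Y_a$.  Give $R_n$ the
  quotient norm defined by the monomials.  After a twist by $-O(\log
  n) I$, it is a system in $\Oo(n[a])$.  So it suffices to bound $\deg
  R_n$ from below.

  Take $\ell = (\ell_1,\ldots,\ell_d)$ and $P$ from (L), and let $S =
  R/(\ell)$.  Multiplication by $\ell_i$ has operator norm at most
  $e^\Lambda$, where $\Lambda = [1,\lambda] + \log(m+1) I$.  Choose
  $j_0$ such that evaluation identifies $S_j$ with $K^P$ for $j \ge
  j_0$.  For $p \in P$, let $e_p \in S_{j_0}$ be non-zero exactly at
  $p$.  Multiplying $e_p$ by the $(j-j_0)$th powers of the coordinates
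  shows that the corresponding line in $S_j$ has degree at least
  $jh(p) - O(1)$.  By Hadamard,
  \begin{equation*}
    \deg S_j \ge j \sum_{p \in P} h(p) - O(1).
  \end{equation*}

  Order the multi-indices $\mu \in \Nn^d$ by length and then
  lexicographically, and filter $R_n$ by the subspaces $\sum_{\mu' \ge
    \mu} \ell^{\mu'} R_{n - |\mu'|}$.  Multiplication by $\ell^\mu$
  maps $S_{n - |\mu|}$ onto the $\mu$th graded piece, with norm at
  most $e^{|\mu| \Lambda}$.  If $n - |\mu| \ge j_0$, this map is
  bijective, because the $\ell_i$ are local parameters at each point
  of $P$.  The other $O(n^{d-1})$ pieces have bounded rank and degree
  at least $-O(n)$.  Summing over $|\mu| \le n$, we get
  \begin{equation*}
    \deg R_n \ge \frac{n^{d+1}}{(d+1)!} \left( \sum_{p \in P} h(p) - d
    \, \delta_a \deg \Lambda \right) - O(n^d).
  \end{equation*}
  The lemma follows from (L), as $d \le m$ and $\deg \Lambda \le 1 +
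  \log(m+1)$.
\end{proof}

The last lemma of this section is a version of Fujita approximation.
\begin{lemma} \label{fujita}
  If $\alpha$ is interior, there are padded tuples $a_n$ and rationals
  $q_n > 0$ such that $[a_n]/q_n$ is $\alpha$-extremal and $\limsup_n
  \chi(a_n)/q_n^{d+1} \le \kappa$.
\end{lemma}
\begin{proof}
  Choose a big $M$ for which the ratio $\vol/\alpha^{d+1}$ is close to
  $\kappa$.  After multiplying $M$ by an integer, we may assume that
  $\conv \Gamma(M)$ accounts for almost all of $\vol(M)$.  Let $a$ be
  the tuple in (\ref{generators}).  Then $\Gamma([a]) \supseteq
  \Gamma(M)$ and $\alpha([a]) \le \alpha(M) + \deg B$.  So the ratio is
  close to $\kappa$ at $[a]$.

  Let $b_N$ be the padding of $a^N$, so that $[b_N] = N[a] + \Theta$.
  For large $N$, the ratio is still close to $\kappa$ at $[b_N]$.  The
  length of $b_N$ does not depend on $N$, and $\delta_{b_N} = O(N^d)$
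  by (\ref{h0}).  Since $\vol([b_N]) \ge N^{d+1} \vol([a])$,
  Lemma~\ref{lower} gives $\chi(b_N) \le (1 + o(1)) \vol([b_N])$.
\end{proof}

\section{The theory $T$} \label{sec:T}
By a \emph{witness} for an inequality $\vol(M) > w$, we mean the
following finite collection of data:
\begin{itemize}
\item An integer $n$, elements $s_j \in F^\times$, divisors $B_j \in
  \Div_0(K)$, and integers $t_j \ge 1$, such that $\deg B_j > t_j$.
\item Identities of the form (\ref{identity}) which imply $[s_j] + B_j
  \le nM$.
\item Linear combinations of the $s_j$, with identities in the local
  ring at the origin which display their values under $\nu$.  These
  must exhibit points of $\Gamma(nM)$ whose convex hull has measure
  greater than $wn^{d+1}/(d+1)!$.
\end{itemize}
A witness exists if and only if $\vol(M) > w$.  Indeed, after clearing
denominators, an inequality in $\Div_0(F)$ is a conjunction of
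inequalities $[x] \le [y]$.  The error $(\log \rho) I$ in
Lemma~\ref{integral} is absorbed by lowering $B_j$ by a small multiple
of $[1,2]$.

Consider the following property of a GVF $K$.
\begin{enumerate}
\item[(P)] Suppose we are given
  \begin{itemize}
  \item $X$ and $\pi$ as in \S\ref{sec:vol}, and a proper closed
    subset $Z \subset X$;
  \item a padded tuple $a$ and positive rationals $q,t,w,\varepsilon$,
    with $\chi(a) < wq^{d+1}$;
  \item tuples $f^{(0)} = (1,\pi), f^{(1)}, \ldots, f^{(l)}$ of units
    on $X \setminus Z$, each beginning with $1$, one of which contains
    all the non-zero coordinate functions;
  \item for each step $D$ of each $f^{(i)}$, a rational $u_D > -1/t$
    and a witness for
    \begin{equation*}
      \vol([a]/q + tD) > w(1 + tu_D)^{d+1}.
    \end{equation*}
  \end{itemize}
  If $D_1,\ldots,D_m$ are the steps of $f^{(i)}$, put $r_i =
  \sum_{j \ge 2} u_{D_j}$ and $R_i = -u_{D_1}$.  Suppose $r_0$ and
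  $R_0$ are positive.  Then there is $y \in X(K) \setminus Z$ such
  that for all $i$,
  \begin{equation*}
    \frac{r_i}{R_0} - \varepsilon \le \frac{h(f^{(i)}(y))}{\hgt(\pi)}
    \le \frac{R_i}{r_0} + \varepsilon.
  \end{equation*}
\end{enumerate}

\begin{definition}
  The theory $T$ is the theory of rich GVFs satisfying (P).  The
  theory $T_k$ says in addition that the characteristic and $\hgt(2)$
  are those of $k$.
\end{definition}

\begin{remark} \label{ce}
  These are computably enumerable theories in continuous logic.  In an
  instance of (S), (D), (L), or (P), fix the rational numbers, the
  lengths of the tuples, and the degrees of the polynomials, and
  quantify over coefficients of height at most $N$.  The hypotheses
  are then strict inequalities between heights, together with
  conditions in the language of rings.  The latter can effectively be
  made quantifier-free, since $K \models ACF$.  The conclusion asks
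  for elements whose heights are bounded computably in terms of the
  fixed data.  The axiom says that the margin by which the hypotheses
  hold, or the infimum of the error in the conclusion, is zero.
  Strictly speaking, this yields the conclusions up to an arbitrarily
  small error, which makes no difference to any of our arguments.
\end{remark}

\begin{lemma} \label{k-model}
  $k \models T_k$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{k-rich}, only (P) needs checking.  By
  Corollary~\ref{upper}, $\vol([a]/q) < w$.  Take $\beta$ from
  Lemma~\ref{support}, applied to $[a]/q$.  The witnesses force
  $\beta(D) > u_D$ for every step $D$.  Therefore $r_i \le
  \beta([f^{(i)}]) \le R_i$.  On $\Div_0(k)$ we have $\beta = \theta
  \deg$, where $\theta \hgt(\pi) = \beta([f^{(0)}]) \ge r_0 > 0$.  So
  $\beta/\theta$ is a GVF structure on $k(X)$ extending that of $k$.
  In it, the generic point of $X$ satisfies the conclusion of (P) with
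  $\varepsilon = 0$.  Now apply Fact~\ref{ec}.
\end{proof}

\begin{lemma} \label{models-ec}
  Every model of $T$ is existentially closed.
\end{lemma}
\begin{proof}
  Let $K \models T$, and let $b$ be a tuple in an extension, not
  contained in $K$.  Let $X$ be the locus of $b$, which we may assume
  to be in standard position, and let $\alpha_0$ be the GVF structure
  on $F = K(b)$.  Take $\pi$, $Z$, and tuples $f^{(i)}$ as in (P).  We
  must find $y \in X(K) \setminus Z$ such that each $h(f^{(i)}(y))$ is
  as close as we like to $\alpha_0([f^{(i)}])$.  For this purpose we
  may replace $\alpha_0$ with a nearby interior structure $\alpha$.

  Take $a_n$ and $q_n$ from Lemma~\ref{fujita}.  For each step $D$,
  choose a rational $u_D$ slightly less than $\alpha(D)$.  By
  Lemma~\ref{tangent}, there is a small rational $t > 0$ such that
  \begin{equation*}
    \liminf_n \vol([a_n]/q_n + tD) > \kappa (1 + tu_D)^{d+1}
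  \end{equation*}
  for all these $D$.  The inequalities persist if we replace $\kappa$
  with a slightly larger rational $w$.  For large $n$, the hypotheses
  of (P) then hold with $a = a_n$ and $q = q_n$.  Both $r_i$ and $R_i$
  are close to $\alpha([f^{(i)}])$, and $\alpha([f^{(0)}]) =
  \hgt(\pi)$.  So (P) provides the point we need.
\end{proof}

\begin{theorem} \label{companion}
  The theory $T_k$ is the complete theory of $k$.  It is the model
  companion of the theory of GVFs with the same characteristic and the
  same $\hgt(2)$ as $k$.
\end{theorem}
\begin{proof}
  By Lemma~\ref{models-ec} and Robinson's test, $T_k$ is model
  complete.  Every GVF of the given kind embeds in an ultrapower of
  $k$, which is a model of $T_k$ by Lemma~\ref{k-model}.  If the GVF is
  itself a model of $T_k$, this embedding is elementary.
\end{proof}
In particular, the models of $T$ are exactly the e.c.\ GVFs.

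\begin{corollary} \label{decidable}
  There is an algorithm which, given a sentence $\psi$ with computable
  connectives and a rational $\varepsilon > 0$, computes the value of
  $\psi$ in $k$ to within $\varepsilon$.
\end{corollary}
\begin{proof}
  The theory $T_k$ is complete and computably enumerable.  By the
  completeness theorem for continuous logic \cite{BP}, we can search
  for proofs of an upper and a lower bound which differ by less than
  $\varepsilon$.
\end{proof}

\section{Amalgamation over balanced subfields} \label{sec:amalg}
Let $E$ be a subfield of a GVF $L$.  For a non-zero $z \in L^m$, let
$V_E(z)$ be the smallest subspace $V \subseteq E^m$ such that $z \in V
\otimes_E L$.
\begin{definition}
  The subfield $E$ is \emph{balanced} in $L$ if for every $m$ and
  every non-zero $z \in L^m$,
  \begin{equation*}
    h(V_E(z)) \le \dim V_E(z) \cdot h_2(z).
  \end{equation*}
\end{definition}

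\begin{remark} \label{slopes}
  Let $U$ be a bundle over $E$ which is a system in $\Oo(M)$, where $M
  \in \Div(L)$.  Write $U^\vee = V(B)$ with $V \subseteq E^m$.  The map
  $U \to L$ is a vector $z \in V \otimes L$ with $V_E(z) = V$ and $\log
  \|z\| \le M + B$.  Moreover, $\deg U = h(V) - \rk U \cdot \deg B$.
  So if $E$ is balanced, then
  \begin{equation*}
    \deg U \le \rk U \cdot \deg M.
  \end{equation*}
\end{remark}

\begin{lemma} \label{ec-balanced}
  An e.c.\ GVF $K$ is balanced in every extension.
\end{lemma}
\begin{proof}
  Let $V = V_K(z)$ and $\varepsilon > 0$.  By existential closedness,
  outside any proper subspace of $V$ there is $z' \in V$ with $h_2(z')
  < h_2(z) + \varepsilon$.  So such vectors span $V$, and Hadamard's
  inequality applies.
\end{proof}

\begin{lemma} \label{algebraic}
  Let $E$ be perfect, and balanced in an algebraically closed GVF $L$.
  \begin{enumerate}
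  \item The GVF structure which $L$ induces on $E^{alg}$ depends only
    on the structure on $E$.
  \item For each finite extension $E'/E$, there is a constant $C$ with
    the following property.  If a bundle $U$ over $E'$ is a system in
    $\Oo(M)$ for some $M \in \Div(L)$, and $U \otimes_{E'} E^{alg} \to
    L$ is injective, then $\deg U \le \rk U \cdot (\deg M + C)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We may assume that $E'/E$ is Galois, with basis $\omega =
  (\omega_1,\ldots,\omega_n)$.  Let $z \in L^m$ be such that $V =
  V_{E^{alg}}(z)$ is defined over $E'$, and let $r = \dim V$.  Over
  $E^{alg}$, the space $V_E(\omega \otimes z)$ is the direct sum of
  the conjugates $\sigma \omega \otimes \sigma V$.  The matrix
  $(\sigma \omega_i)$ is invertible and independent of $z$ and $m$, so
  \begin{equation} \label{restriction}
    h(V_E(\omega \otimes z)) = \sum_\sigma h(\sigma V) + O(r).
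  \end{equation}
  Since $E$ is balanced, we get $\frac{1}{n} \sum_\sigma h(\sigma V)
  \le r(h_2(z) + C)$, with $C$ depending only on $\omega$.

  Apply this to $z^N$, where $z$ is a tuple from $E'$, and let $N \to
  \infty$.  It shows that $h(z)$ is at least the average of the
  $h(\sigma z)$.  The same holds for each conjugate of $z$, so all
  conjugates have the same height.  Now (\ref{restriction}) computes
  $h(z)$ as a limit of heights in $E$, proving (1).  It also follows
  that $h(V) \le r(h_2(z) + C)$ in general, which gives (2) as in
  Remark~\ref{slopes}.
\end{proof}

\begin{proposition} \label{amalgamation}
  Let $E$ be a perfect GVF which is balanced in two algebraically
  closed GVFs $L$ and $L'$.  Then $L$ and $L'$ embed over $E$ in a
  common GVF.
\end{proposition}
\begin{proof}
  By Lemma~\ref{algebraic}.1, we can identify the two copies of
  $E^{alg}$ as GVFs.  The ring $A = L \otimes_{E^{alg}} L'$ is a normal
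  domain.  Let $L''$ be its fraction field.

  \begin{claim} \label{positive}
    If $M \in \Div_0(L)$, $M' \in \Div_0(L')$, $s \in (L'')^\times$,
    and $[s] \le M + M'$, then $\deg M + \deg M' \ge 0$.
  \end{claim}
  \begin{proof}
    After multiplying by an integer, write $M = [a] - [f]$ and $M' =
    [a'] - [f']$, with all entries non-zero.  Each product $y = s f_i
    f'_j$ satisfies $[y] \le [a \otimes a']$.  Fix $\varepsilon > 0$
    and apply Lemma~\ref{integral} with $\rho = e^\varepsilon$, using a
    common $n_0$.  In particular $y$ is integral over $A$, so $y$ and
    $s$ lie in $A$.  Choose tuples $w$ from $L$ and $w'$ from $L'$ such
    that every $y^l$ with $0 \le l < n_0$ is a sum of terms $w_i
    \otimes w'_j$.

    Let $Q_n \subseteq L$ be the $E^{alg}$-span of the products $w_i
    a^\mu$ with $n - n_0 < |\mu| \le n$, with the quotient norm defined
    by these generators.  Define $Q'_n \subseteq L'$ similarly.  By
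    Lemma~\ref{integral}, each $y^n$ lies in $Q_n \otimes Q'_n$ and has
    logarithmic norm at most $(\varepsilon n + O(1)) I$.

    Let $U_n \subseteq L$ and $U'_n \subseteq L'$ be the smallest
    $E^{alg}$-subspaces with $s^n \in U_n \otimes U'_n$.  They have the
    same dimension $r$.  The map $u \mapsto (f_i^n u)_i$ embeds $U_n$
    in a sum of copies of $Q_n$.  Give $U_n$ the induced norm, and do
    the same for $U'_n$.  Then $s^n$ defines a bijection $U_n^\vee \to
    U'_n$ of logarithmic norm at most $(\varepsilon n + O(1)) I$.  So
    \begin{equation*}
      \deg U_n + \deg U'_n \ge -r(\varepsilon n + O(1)).
    \end{equation*}

    On the other hand, $Q_n$ has polynomially many generators.  Hence
    $U_n$ is a system in $\Oo(nM + B + O(\log n) I)$, where $B \in
    \Div_0(L)$ is independent of $n$.  Likewise for $U'_n$.  All these
    bundles are defined over one finite extension of $E$, namely a
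    field of definition of the loci of $(a,f,w)$ and $(a',f',w')$ over
    $E^{alg}$.  By Lemma~\ref{algebraic}.2,
    \begin{equation*}
      \deg U_n + \deg U'_n \le r(n \deg M + n \deg M' + O(\log n)).
    \end{equation*}
    Therefore $\deg M + \deg M' \ge -\varepsilon$.
  \end{proof}

  Let $N \subseteq \Div_0(L'')$ be the subspace spanned by $\Div_0(L)$,
  $\Div_0(L')$, and the divisors $[s]$.  By the claim, the map $M + M'
  + q[s] \mapsto \deg M + \deg M'$ is a well-defined positive
  functional on $N$.  Every element of $\Div_0(L'')$ is bounded above
  by an element of $N$, as one sees by clearing denominators and using
  the triangle inequality in $A$.  By Hahn--Banach, the functional
  extends to a positive functional on $\Div_0(L'')$.  This is the
  desired GVF structure.
\end{proof}

\begin{corollary} \label{elementary}
  An isomorphism of GVFs between perfect balanced subfields of two
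  models of $T$ is a partial elementary map.
\end{corollary}
\begin{proof}
  Embed the amalgam in a model of $T$, and apply
  Theorem~\ref{companion}.
\end{proof}

\section{Stability} \label{sec:stable}
\begin{proposition} \label{hull}
  Let $K \preceq L$ be models of $T$, and let $b$ be a finite tuple
  from $L$.  Then $K(b)$ is contained in a perfect balanced subfield of
  $L$ which is countably generated over $K$.
\end{proposition}
\begin{proof}
  Suppose not.  Build a continuous chain $(K_\xi : \xi < \omega_1)$ of
  perfect subfields of $L$, containing $K(b)$ and countably generated
  over $K$, together with vectors $z_\xi$ over $K_{\xi+1}$ which show
  that $K_\xi$ is not balanced.  For limit $\xi$, the space
  $V_{K_\xi}(z_\xi)$ is defined over an earlier field in the chain.  By
  Fodor's lemma, uncountably many of these spaces are defined over the
  same earlier field.  Uncountably many of those are then defined over
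  a single finitely generated extension $F$ of $K(b)$ inside it.  By
  Lemma~\ref{ec-balanced}, $F \ne K$.  Let $d$ and $\gamma$ be as in
  \S\ref{sec:bundles}.

  For these $\xi$, let $E_\xi$ be the dual of $V_{K_\xi}(z_\xi)$,
  viewed as a bundle over $F$.  Write $E_\xi = W(B)$ with $W \subseteq
  F^n$, and choose full flags in $E_\xi$ and $F^n/W$.  By the
  pigeonhole principle, there is an infinite increasing sequence of
  indices, which we rename $1, 2, \ldots$, such that
  \begin{itemize}
  \item $n$ and $r = \rk E_j$ do not depend on $j$;
  \item $\deg E_j/r \ge h_2(z_j) + \varepsilon$ for a fixed
    $\varepsilon > 0$;
  \item $|\deg|$ and $|\gamma|$ are bounded by a fixed $C$ on all the
    successive quotients of the flags.
  \end{itemize}

  Put $G_N = E_1 \otimes \cdots \otimes E_N$.  Evaluation at $z_j$ is
  injective on $E_j \otimes_F K_j$, and $K_j$ contains the coordinates
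  of $z_1,\ldots,z_{j-1}$.  By induction, evaluation at $z_1 \otimes
  \cdots \otimes z_N$ is an injection $G_N \to L$.  Its norm is at most
  $\prod \|z_j\|$.  For $M \in \Div(F)$, set
  \begin{equation*}
    u = \deg M + \sum_{j \le N} h_2(z_j), \qquad v = \gamma(M) + CN.
  \end{equation*}
  Let $U$ be a system in $G_N(M)$, over $K$.  By
  Lemma~\ref{ec-balanced} and Remark~\ref{slopes}, $\deg U \le u \rk
  U$.  By (\ref{h0}) and the flags in the $E_j$, we have $\rk U \le
  r^N (1+v)^d$ if $v \ge 0$, and $U = 0$ otherwise.  Thus
  $\varphi(G_N(M)) = 0$ unless $u, v \ge 0$, in which case
  \begin{equation} \label{few-sections}
    \varphi(G_N(M)) \le r^N u (1+v)^d.
  \end{equation}

  Fix small $\delta, \eta > 0$, put $\alpha = \deg + \delta \gamma$,
  and define
  \begin{equation*}
    \Phi(G) = \sup_{M \in \Div(F)} \varphi(G(M)) \, e^{-\eta \alpha(M)}.
  \end{equation*}
  Note that $\Phi(G(M)) = e^{\eta \alpha(M)} \Phi(G)$, and that
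  $\Phi(G_0) > 0$ because $K$ has divisors of positive degree.  The
  function $u(1+v)^d e^{-\eta u - \eta \delta v}$ is bounded for $u, v
  \ge 0$.  So (\ref{few-sections}) gives
  \begin{equation} \label{Phi-upper}
    \log \frac{\Phi(G_N)}{r^N} \le \eta \sum_{j \le N} h_2(z_j) + \eta
    \delta C N + O(1),
  \end{equation}
  where the last term does not depend on $N$.  In particular,
  $\Phi(G_N)$ is finite.

  Now write $E_{N+1} = W(B)$ as above, and let $\Oo(M_i)$ be the
  successive quotients of $F^n/W$.  Apply Lemma~\ref{key} to each
  $G_N(M)$ and take the supremum over $M$.  We get
  \begin{equation*}
    \Phi(G_N \otimes W) \ge \left( n - \sum_{i = 1}^{n-r} e^{\eta
      \alpha(M_i)} \right) \Phi(G_N).
  \end{equation*}
  Since $\sum \alpha(M_i) = -\alpha(\det W)$, the factor in
  parentheses is $r + \eta \alpha(\det W) + O(\eta^2)$.  Twisting by
  $B$, we find that for small $\eta$,
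  \begin{equation*}
    \log \frac{\Phi(G_{N+1})}{r \Phi(G_N)} \ge \eta \,
    \frac{\alpha(\det E_{N+1})}{r} - C' \eta^2 \ge \eta
    \bigl(h_2(z_{N+1}) + \varepsilon - \delta C - C' \eta\bigr),
  \end{equation*}
  where $C'$ depends only on $n$ and $C$.  Sum these inequalities,
  compare with (\ref{Phi-upper}), and let $N \to \infty$.  The result
  is $\varepsilon \le 2 \delta C + C' \eta$.  This is false when
  $\delta$ and $\eta$ are small enough.
\end{proof}

\begin{theorem} \label{stable}
  The theory $T_k$ is stable.
\end{theorem}
\begin{proof}
  Let $K \models T_k$.  It suffices to show that there are at most
  $|K|^{\aleph_0}$ complete types over $K$ in finitely many variables
  \cite{BU}.  Realize a type by a tuple $b$ in some $L \succeq K$, and
  take a balanced subfield $E \supseteq K(b)$ as in
  Proposition~\ref{hull}.  By Corollary~\ref{elementary}, the type is
  determined by the isomorphism class of $(E,b)$ as a GVF over $K$.
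  There are at most $|K|^{\aleph_0}$ choices for the underlying field
  with its tuple, because $E/K$ is countably generated.  For each of
  them, there are at most $|K|^{\aleph_0}$ GVF structures by
  Corollary~\ref{few}.
\end{proof}

\section{Open questions} \label{sec:open}
\subsection{Forking and imaginaries}
Since $T_k$ is stable, a type over a model has a unique non-forking
extension to any larger model.  Can this extension be computed from an
extremal sequence, by the formula in Lemma~\ref{tangent}?  Which sorts
must be added in order to code canonical bases?

\subsection{Effective bounds}
The algorithm in Corollary~\ref{decidable} is an unbounded search.  It
would be useful to bound the size of the witnesses in (P) in terms of
the degrees, the heights, and the precision.  This amounts to an
effective form of Lemma~\ref{fujita}.

\subsection{Named valuations}
The present results and those of \cite{J} suggest a common
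generalization.  Expand the language of GVFs by $n$ valuation rings.
Is there a model companion after naming the joins, and if so, is it
NTP${}_2$ in the sense of continuous logic?  By \cite{J}, it cannot be
NIP unless the rings form a chain.

\begin{thebibliography}{99}

\bibitem{BY} I.~Ben Yaacov.  Continuous first order logic for unbounded
  metric structures.  \emph{J. Math. Log.} 8 (2008), 197--223.

\bibitem{BDHS} I.~Ben Yaacov, P.~Destic, E.~Hrushovski, and
  M.~Szachniewicz.  Globally valued fields: foundations.
  arXiv:2409.04570.

\bibitem{BH} I.~Ben Yaacov and E.~Hrushovski.  Globally valued function
  fields: existential closure.  arXiv:2212.07269.

\bibitem{BP} I.~Ben Yaacov and A.~P. Pedersen.  A proof of completeness
  for continuous first-order logic.  \emph{J. Symbolic Logic} 75
  (2010), 168--190.

\bibitem{BU} I.~Ben Yaacov and A.~Usvyatsov.  Continuous first order
  logic and local stability.  \emph{Trans. Amer. Math. Soc.} 362
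  (2010), 5213--5259.

\bibitem{Ber} V.~Berkovich.  \emph{Spectral theory and analytic
  geometry over non-Archimedean fields}.  Amer. Math. Soc., 1990.

\bibitem{BGS} J.-B. Bost, H.~Gillet, and C.~Soul\'e.  Heights of
  projective varieties and positive Green forms.  \emph{J. Amer. Math.
    Soc.} 7 (1994), 903--1027.

\bibitem{BC} S.~Boucksom and H.~Chen.  Okounkov bodies of filtered
  linear series.  \emph{Compos. Math.} 147 (2011), 1205--1229.

\bibitem{BDPP} S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and
  T.~Peternell.  The pseudo-effective cone of a compact K\"ahler
  manifold and varieties of negative Kodaira dimension.  \emph{J.
    Algebraic Geom.} 22 (2013), 201--248.

\bibitem{BFJ} S.~Boucksom, C.~Favre, and M.~Jonsson.  Differentiability
  of volumes of divisors and a problem of Teissier.  \emph{J. Algebraic
    Geom.} 18 (2009), 279--308.

\bibitem{DP} S.~David and P.~Philippon.  Minorations des hauteurs
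  normalis\'ees des sous-vari\'et\'es des tores.  \emph{Ann. Scuola
    Norm. Sup. Pisa} 28 (1999), 489--543.

\bibitem{DHS} P.~Destic, N.~Hultberg, and M.~Szachniewicz.  Continuity
  of heights in families and complete intersections in toric
  varieties.  Preprint, 2024.

\bibitem{FW} G.~Faltings and G.~W\"ustholz.  Diophantine approximations
  on projective spaces.  \emph{Invent. Math.} 116 (1994), 109--138.

\bibitem{GS} E.~S. Golod and I.~R. Shafarevich.  On the class field
  tower.  \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 28 (1964), 261--272.

\bibitem{J} W.~Johnson.  Finite burden in multivalued algebraically
  closed fields.  arXiv:1905.04991.

\bibitem{KK} K.~Kaveh and A.~G. Khovanskii.  Newton--Okounkov bodies,
  semigroups of integral points, graded algebras and intersection
  theory.  \emph{Ann. of Math.} 176 (2012), 925--978.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}.  Convex bodies
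  associated to linear series.  \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}
  42 (2009), 783--835.

\bibitem{LX} B.~Lehmann and J.~Xiao.  Convexity and Zariski
  decomposition structure.  \emph{Geom. Funct. Anal.} 26 (2016),
  1135--1189.

\bibitem{MR} S.~Montenegro and S.~Rideau-Kikuchi.  Pseudo $T$-closed
  fields.  arXiv:2304.10433.

\bibitem{RT} D.~Roy and J.~L. Thunder.  An absolute Siegel's lemma.
  \emph{J. Reine Angew. Math.} 476 (1996), 1--26.

\bibitem{Sz} M.~Szachniewicz.  Existential closedness of
  $\overline{\Qq}$ as a globally valued field via Arakelov geometry.
  arXiv:2306.06275.

\bibitem{Z} S.~Zhang.  Small points and adelic metrics.  \emph{J.
    Algebraic Geom.} 4 (1995), 281--300.

\end{thebibliography}

\end{document}
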